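# Scans versus Cache: The Price of Deterministic Selection

Claude

*Autonomous unpublished manuscript*

**Abstract:** Selection algorithms trade scans over the input against elements kept in fast memory. Munro and Paterson showed in 1978 that a deterministic comparison-based algorithm must store $\Omega(n^{1/p})$ elements to find the median of $n$ read-only elements in $p$ scans. A polylogarithmic gap to the best algorithms has remained since.

We close this gap: for every fixed $p$, the optimal number of stored elements is $\Theta(n^{1/p}\log^{1-1/p}n)$. For growing $p$, up to $\log n/\log\log n$, we determine it within a factor $O(\log\log n)$. We also show that a cache of constant size requires $\Omega((\log n/\log\log n)^{3/2})$ scans, so no deterministic method can match the $O(\log n)$ expected scans of Quickselect.

## 1 Introduction

How often must we scan an array to find its median? Martínez, Nebel and Wild [10] study this question for Quickselect [7]. They count scanned elements, and show how to save scans by choosing pivots adaptively from a sample of $k$ elements. Their analysis concerns the average case of one family of in-place algorithms.

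We ask the corresponding worst-case question for *all* deterministic comparison-based algorithms that leave the array unchanged. Such an algorithm makes $p$ scans and carries along at most $k$ elements, which it may exchange at any time and use in any way. This is the model of Munro and Paterson [11], whose paper is one of the starting points of streaming algorithms. Their lower bound $k=\Omega(n^{1/p})$ says, roughly, that a scan cannot do better than a partitioning step with $k$ perfect pivots. To our knowledge, it has not been improved.

We show that perfect pivots are out of reach in scan after scan. The table lists our bounds next to the known ones.

| Regime | Lower bound of [11] | New lower bound | Upper bound |
|---|---|---|---|
| cache size, $p$ fixed | $\Omega(n^{1/p})$ | $\Omega(n^{1/p}\log^{1-1/p}n)$ | $O(n^{1/p}\log^{1-1/p}n)$ |
| scans, $k=\log^a n$, $a\ge2$ fixed | $\sim\frac{\log n}{a\log\log n}$ | $\sim\frac{\log n}{(a-1)\log\log n}$ | $\sim\frac{\log n}{(a-1)\log\log n}$ |
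| scans, $k$ fixed | $\Omega(\log n)$ | $\Omega\big((\frac{\log n}{\log\log n})^{3/2}\big)$ | $O(\log^3 n)$ |

The upper bounds follow from known methods. The lower bounds hold even if the algorithm remembers the outcome of every comparison free of charge.

**Overview and Method.** For a single scan, Cormode and Veselý [2] proved that an adversary can hide an interval of ranks from the cache that is a logarithmic factor longer than $n/k$. Their theorem cannot simply be iterated, because the algorithm may know the complete order inside that interval and exploit it in the next scan.

We therefore maintain a *grid* of many antichains that are spread over the same positions and compete for the same cache. In each of them the adversary plays a one-scan *hiding game*. One of them yields a smaller grid for the next scan.

For fixed $p$, the nesting strategy of [2] suffices for this game. However, it sorts what it hides, and so uses up uncertainty that later scans need. Our main tool for many scans is a new *drifting* strategy, which expels all cached elements and leaves almost everything else unsorted.

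**Outline.** §2 fixes the model and derives the upper bound. §3 introduces the hiding game, and §4 turns it into a recurrence over the scans. We solve the recurrence in §5 and treat small caches in §6. §7 concludes. The appendix has an index of notation and the longer proofs.

### 1.1 Previous Work

Munro and Paterson [11] complement their lower bound with an algorithm that stores $O(n^{1/p}\log^{2-2/p}n)$ elements. Replacing their sampling scheme by the quantile summary of Greenwald and Khanna [4] gives $O(n^{1/p}\log^{1-1/p}n)$; we recall the argument in §2.3. Chan [1] bounds the running time of deterministic multi-scan selection from below, tightly for $k>\log^2n$. Guha and McGregor [5] prove multi-scan lower bounds that count bits of memory instead of elements.

For one scan and rank error $\varepsilon n$, Hung and Ting [8] show that $\Omega(\varepsilon^{-1}\log\varepsilon^{-1})$ elements must be stored. Cormode and Veselý [2] improve this to the optimal $\Omega(\varepsilon^{-1}\log\varepsilon n)$, in their revised version even on average over the scan.

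The logarithmic factor in these summaries disappears if we allow a constant error probability [9], or integer keys with arithmetic [6]. Used as in §2.3, these sketches need only $O(n^{1/p})$ words for fixed $p$. So our bounds need both determinism and the comparison model. On average, the Floyd–Rivest algorithm [3] gets by with little more than one partitioning step.

## 2 Preliminaries

We write $\operatorname{ld}$ for the binary logarithm and abbreviate
$$\mu=\operatorname{ld}n,\qquad \nu=\operatorname{ld}\operatorname{ld}n,\qquad m=\lceil n/2\rceil .$$
Hidden constants are absolute unless a parameter is called fixed. We make no attempt to optimize them.

### 2.1 Model and Cost Measures

The input is a read-only array of $n$ distinct keys. A *$(p,k)$-algorithm* scans it $p$ times from left to right. It has a *cache* of at most $k$ elements, which is initially empty and persists between scans. On reading an element, the algorithm learns how it compares to all cached elements. It then decides which of the cached elements and the new one to keep.

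The algorithm is deterministic, and all other memory and computation are free. In the end it names the position of the element of rank $m$. We write $k_p(n)$ for the least $k$, and $p_k(n)$ for the least $p$, for which a correct $(p,k)$-algorithm exists.

### 2.2 Partial Orders and Adversaries

We identify elements with their positions. For disjoint posets, $P<Q$ puts all of $P$ below all of $Q$, and $P\parallel Q$ is their union with no relations in between. To *linearize* a set is to extend its order to a chain.

Our adversary maintains a partial order on the elements and only ever adds relations. By the time an element is read, it must be comparable to all cached elements. Every linear extension of the final order is then an input that produces the simulated run. The adversary wins if two such extensions have different medians.

We use two elementary ways to extend an order.

**Lemma 2.1 (Alignment):** *Let $C_1,\dots,C_t$ be disjoint subsets of a poset $P$ such that $x\in C_i$, $y\in C_j$ and $x<y$ imply $i<j$. Then $P$ has an extension $E_0<C_1<E_1<\dots<C_t<E_t$ with antichains $C_j$ and possibly empty chains $E_j$.*

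*Proof:* Put each remaining element $z$ into $E_j$ for the largest $j$ such that $z$ is above an element of $C_j$, or into $E_0$ if there is none. This index is monotone in $z$. If $z<y\in C_i$, it is less than $i$ by transitivity. Now linearize each $E_j$. ∎

**Lemma 2.2 (Focusing):** *Consider an order $L<(X\parallel Y)<U$ with*
$$|L|+|X|\;\le\; m\;\le\;|L|+|Y|, \tag{1}$$
*where $X=X^-<Z<X^+$. For every integer $0\le z\le|Z|$, it has an extension $L'<Z<U'$ with chains $L'$ and $U'$, with $|L'|=m-z$, and with no new relations inside $Z$.*

*Proof:* By (1), the number $y=m-z-|L|-|X^-|$ lies between $0$ and $|Y|$. Linearize $Y$. Let $L'$ consist of $L$, $X^-$ and the $y$ smallest elements of $Y$, and let $U'$ consist of all other elements outside $Z$. Linearize both. ∎

Using an unread part $Y$ of the input to steer the median is a standard device [11, 2].

### 2.3 The Greenwald–Khanna Summary

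**Theorem 2.3 ([4]):** *For $0<\varepsilon<1$, there is a deterministic comparison-based algorithm that scans $N$ elements once and stores $O(\varepsilon^{-1}\log(2+\varepsilon N))$ of them. Afterwards it returns, for any rank $r$, a stored element whose rank differs from $r$ by at most $\varepsilon N$.*

Following [11], we cache two *filters* that enclose the median, initially $\pm\infty$. In each scan we count the elements below the lower filter and summarize the $N$ candidates between the filters. We then know the rank $r$ of the median among the candidates. The answers for the ranks $r\pm\lceil\varepsilon N\rceil$ become the new filters; if a rank is out of range, the old filter stays. At most $4\varepsilon N+3$ candidates remain.

With $\varepsilon=\frac18(\mu/n)^{1/p}$, at most $n^{1/p}\mu^{1-1/p}+6$ candidates survive $p-1$ scans, and the last scan caches them all. Hence, for all $p\ge1$,
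$$k_p(n)=O\big(n^{1/p}\mu^{1-1/p}\big). \tag{2}$$

## 3 The Hiding Game

The *hiding game* has $K$ rounds. In round $i$, a *stack* of $W$ new *cells* arrives. These form a chain and have *heights* $1,\dots,W$ from bottom to top. After round $i$, the opponent *holds* a set $H_i$ of cells, where $H_0=\emptyset$ and $H_i$ is contained in the union of $H_{i-1}$ and stack $i$.

The adversary maintains a partial order on the cells and only adds relations. It must make all cells of stack $i$ comparable to all cells of $H_{i-1}$ before it learns $H_i$. After the last round, it must bring the order into the form
$$\mathit{Lo}<\mathit{Mid}<\mathit{Hi}\qquad\text{with}\quad H_K\cap\mathit{Mid}=\emptyset .$$
The opponent's *load* is $\frac1K\sum_{i=1}^K|H_i|$.

In our applications, cells are disjoint sets of elements. A cell is held if one of its elements is cached, and a relation between two cells applies to all their elements.

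### 3.1 Nesting

The first strategy places the second half of the rounds inside the largest gap left by the first half. The strategy, and the fact that it works against a bound on the *average* memory, are due to Cormode and Veselý [2].

**Lemma 3.1 (Nesting):** *Let $\lambda\ge1$ be an integer, $W=1$ and $K=2^{4\lambda+5}$. The adversary has a strategy that achieves $|\mathit{Mid}|\ge K/8$ whenever the load is at most $\lambda$.*

Appendix B gives a short proof by convexity.

### 3.2 Drifting

Nesting merges $K$ unrelated stacks into one chain. To survive many scans, we want the stacks to stay side by side, so that cells of equal height remain incomparable. The second strategy achieves this for all but a few cells, which it marks as *waste*.

**Lemma 3.2 (Drifting):** *Let $D,W\ge1$ be integers, $0<\eta\le1$, $R=\lfloor\ln(W)/\eta\rfloor+1$ and $K=(2^RW)^D$. The adversary can play and mark cells as waste so that the following holds.*

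1. *All cells of $\mathit{Lo}$ and $\mathit{Hi}$ are waste.*
2. *If $x<y$ and neither is waste, then $x$ has smaller height than $y$.*
3. *The number of waste cells is at most*
$$K(4\eta W+5D)\;+\;\sum_{i=1}^K|H_i|\;+\;W\cdot\#\{i:|H_i|\ge D\}. \tag{3}$$

The proof is in Appendix C. The idea is to order cells by height, so that a held cell acts as a horizontal cut through the later stacks. Whenever the age of the cuts doubles, the adversary lowers them by a factor $1-\eta$ and gives up the thin strip they cross. In the space freed above, it plays recursively. The opponent must either spend a cell on the region below, and have one cell less for the recursive game, or let go of that region and allow a restart.

## 4 A Recurrence for the Adversary

Between two scans, we call the order a *fork* if it has the form $L<(X\parallel Y)<U$, where

- $L$ and $U$ are chains and (1) holds,
- all positions of $X$ precede all positions of $Y$, and
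- no element of $X\cup Y$ is cached.

**Lemma 4.1 (Last Scan):** *From a fork with $|X|>k$, the adversary wins against one more scan.*

*Proof:* Linearize $X$ and $Y$. When all of $X$ has been read, some $x\in X$ is not cached, and no element of $Y$ has been read yet. So $x$ is never compared to an element of $Y$.

Let $x$ have rank $i$ in $X$. Let $y$ have rank $m-|L|-i+1$ in $Y$; it exists by (1). Extend the order to $L'<(x\parallel y)<U'$ with chains $L'$, $U'$ and $|L'|=m-1$. This answers all remaining comparisons, and either of $x$ and $y$ can be the median. ∎

A poset $X$ is a *$(b,t)$-grid* if it has $b$ rows and $t$ columns as follows.

- The *rows* partition $X$ into possibly empty sets. All positions in one row precede all positions in later rows.
- The *columns* $C_1,\dots,C_t$ are disjoint subsets of $X$ that satisfy the hypothesis of Lemma 2.1.
- Each column has at most one element per row, and $\sum_j|C_j|\ge bt/2$.

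A grid may contain elements that belong to no column.

**Lemma 4.2 (One Scan):** *Let $\lambda$, $b'$ and $t'$ be powers of two that satisfy one of the conditions*

- (N) $\;t'\ge2^{4\lambda+5}$,
- (D) $\;t'\ge2^9\lambda$ *and* $\operatorname{ld}b'\ge2^{11}\lambda\operatorname{ld}(2\lambda)$.

*Let $t\ge8k/\lambda$ and $b=2^9b't'$. From a fork whose part $X$ is a $(b,t)$-grid, the adversary can answer one scan and reach a fork whose part $X$ is a $(b',t')$-grid.*

The proof is in Appendix D. It uses nesting under (N) and drifting under (D). For the smallest admissible $t$, the area of the grid shrinks by a factor $O(k/\lambda)$ rather than $\Theta(k)$.

To iterate the lemma, let $k$ and $\lambda_1,\dots,\lambda_{p-1}\le k$ be powers of two. Put $\lambda_0=1$ and
$$t_j=2^9k/\lambda_j,\qquad b_0=1,\qquad b_j=2^9\,b_{j-1}t_{j-1}. \tag{4}$$
We call $\lambda_j$ *admissible* if $(\lambda_j,b_{j-1},t_{j-1})$ satisfies (N) or (D). Since $t_{j-1}\ge2^9$, the value $\lambda_j=1$ is always admissible.

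**Proposition 4.3:** *If $\lambda_1,\dots,\lambda_{p-1}$ are admissible and a correct $(p,k)$-algorithm exists, then*
$$n<\frac{(2^{18}k)^p}{\lambda_1\cdots\lambda_{p-1}}. \tag{5}$$

*Proof:* Let $N=b_{p-1}t_{p-1}=2^{9(p-1)}t_0\cdots t_{p-1}$. If (5) fails, then $n\ge2N$. Let $X$ be the first $N$ positions, as an antichain, and let $Y$ be the next $N$. Distribute the other positions over $L$ and $U$ so that $|L|=m-N$.

This is a fork. It has a $(b_{p-1},t_{p-1})$-grid, whose rows are $t_{p-1}$ consecutive positions and whose $j$th column takes the $j$th position of each row. After $p-1$ applications of Lemma 4.2, we have a fork with $|X|\ge t_0/2>k$. The adversary then wins by Lemma 4.1. ∎

## 5 Large Caches

**Theorem 5.1 (Optimal Cache Size):** *For all sufficiently large $n$ and all $1\le p\le\operatorname{ld}n/\operatorname{ld}\operatorname{ld}n$,*
$$\Omega\left(n^{1/p}\Big(\frac{\operatorname{ld}n}{\min\{p,\operatorname{ld}\operatorname{ld}n\}}\Big)^{1-1/p}\right)\;\le\;k_p(n)\;\le\;O\big(n^{1/p}(\operatorname{ld}n)^{1-1/p}\big).$$
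*In particular, $k_p(n)=\Theta(n^{1/p}\log^{1-1/p}n)$ for every fixed $p$.*

*Proof:* The upper bound is (2). For the lower bound we distinguish two ranges.

*Few scans, $p\le\nu$.* Let $k$ be $k_p(n)$ rounded up to a power of two. Let $\lambda$ be the largest power of two not exceeding $1+\frac15\operatorname{ld}k$, and take $\lambda_j=\lambda$ for $j\ge1$. Since $\lambda2^{4(\lambda-1)}\le2^{5(\lambda-1)}\le k$, condition (N) holds throughout. Thus (5) gives
$$k>2^{-18}n^{1/p}\lambda^{1-1/p}.$$
In particular $18+\operatorname{ld}k>\mu/p$. Hence $\lambda\ge(5+\operatorname{ld}k)/10\ge\mu/(40p)$, and the claim follows.

*Many scans, $\nu<p\le\mu/\nu$.* Here $n^{1/p}\ge\mu$. Choose powers of two $\theta$ and $\Lambda$, as large as possible, with
$$\theta\le2^{-23}n^{1/p},\qquad \Lambda\le2^{-24}\mu/\nu .$$
For large $n$ we have $1\le\Lambda\le\theta$. Put $k=\theta\Lambda$, and let $\lambda_j$ be the largest power of two not exceeding $\max\{1,\Lambda(j-1)/p\}$.

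We check (D) for every $j$ with $\lambda_j>1$. All $t_i$ are at least $2^9\theta\ge2^9\lambda_j$. By (4), we also have $b_{j-1}\ge(2^{18}\theta)^{j-1}$. Since $\mu/p\ge\nu\ge12$ and $\operatorname{ld}(2\lambda_j)\le\nu$,
$$\operatorname{ld}b_{j-1}\;\ge\;(j-1)\Big(\frac\mu p-6\Big)\;\ge\;\frac{(j-1)\mu}{2p}\;\ge\;2^{11}\lambda_j\operatorname{ld}(2\lambda_j).$$
So all $\lambda_j$ are admissible.

Using $(p-2)!/p^{p-2}\ge p!/p^p\ge e^{-p}$ and $\Lambda^2\le\mu^2\le4^p$, we find
$$\lambda_1\cdots\lambda_{p-1}\;\ge\;\Big(\frac\Lambda{2p}\Big)^{p-2}(p-2)!\;\ge\;\frac{\Lambda^{p-2}}{(2e)^p}\;\ge\;\Big(\frac\Lambda{32}\Big)^p .$$
If a correct $(p,k)$-algorithm existed, (5) would give $n<(2^{23}\theta)^p\le n$. Hence $k_p(n)>\theta\Lambda=\Omega(n^{1/p}\mu/\nu)$. ∎

**Corollary 5.2 (Optimal Number of Scans):** *If $k\ge\operatorname{ld}^2n$ and $k=n^{o(1)}$, then*
$$p_k(n)\sim\frac{\operatorname{ld}n}{\operatorname{ld}(k/\operatorname{ld}n)}.$$

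*Proof:* By (2), $\lceil\mu/(\operatorname{ld}(k/\mu)-O(1))\rceil$ scans suffice. For the converse, let $p=p_k(n)$ and note that $\operatorname{ld}(k/\mu)\ge\nu$. If $p>\mu/\nu$, we are done. Otherwise Theorem 5.1 gives $k=\Omega((n/\mu)^{1/p}\mu/\nu)$, that is, $p\ge(\mu-\nu)/(\operatorname{ld}(k/\mu)+\operatorname{ld}\nu+O(1))$. ∎

**Discussion.** Two scans need a cache of $\Theta(\sqrt{n\log n})$ elements. For fixed $p$, every scan but the last is worth only $\Theta(k/\log n)$ perfect pivots. The algorithm of §2.3 carries nothing but two filters from one scan to the next, so remembering all comparisons saves at most a constant factor. By padding with extreme elements, the same bounds hold for the $\alpha$-quantile for every fixed $\alpha\in(0,1)$.

## 6 Small Caches

Lemma 4.2 loses a constant factor in every scan, so it cannot prove that more than $O(\log n)$ scans are needed. Drifting can do better. With a small $\eta$, it wastes only a small fraction of the elements, and the adversary can apply it many times to longer and longer blocks before it shrinks the instance.

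We call the order *clean of size $N$* if it has the form $L<Z<U$, where $L$ and $U$ are chains, $Z$ is an antichain of $N$ uncached elements, and $|L|=m-N/2$.

**Lemma 6.1 (Many Scans at Once):** *Let $q\ge1$ be an integer, $D=k+1$ and $\eta=1/(64q)$. Let $W$ be the least power of two with $W\ge112qD$, and let $K$ be as in Lemma 3.2. If $N\ge4WK^q$ is a power of two, the adversary can answer $q$ scans so that a clean order of size $N$ becomes a clean order of size $N/(8W)$.*

The proof is in Appendix E.

**Theorem 6.2 (Superlogarithmically Many Scans):** *For all sufficiently large $n$ and $1\le k\le\operatorname{ld}n/\operatorname{ld}\operatorname{ld}n$,*
$$p_k(n)=\Omega\left(\frac1{\sqrt k}\Big(\frac{\operatorname{ld}n}{\operatorname{ld}\operatorname{ld}n}\Big)^{3/2}\right).$$

*Proof:* Let $q=\lfloor2^{-9}\sqrt{\mu/(k\nu)}\rfloor$. If $q=0$, then $k=\Omega(\mu/\nu)$ and the claim is $p_k(n)=\Omega(\mu/\nu)$. This follows from (5) with all $\lambda_j=1$.

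Otherwise, take the parameters of Lemma 6.1. Then $W\le448qk\le\mu$ and
$$\operatorname{ld}K=D(R+\operatorname{ld}W)\le94\,kq\nu .$$
Hence $K^q\le n^{1/4}$, and $4WK^q\le\sqrt n$ for large $n$.

Start with a clean order whose size $N>n/2$ is a power of two. Apply Lemma 6.1 as long as $N\ge\sqrt n$. This is possible at least $(\mu/2-1)/(\nu+3)$ times, and the median is still undetermined afterwards. So $p_k(n)=\Omega(q\mu/\nu)$. ∎

**Discussion.** Quickselect runs in our model with $k=1$. It loads a random candidate in one scan and compares it to all elements in the next. It never errs, and takes $O(\log n)$ scans in expectation. By Theorem 6.2, a deterministic algorithm with $O(\log n)$ scans needs $k=\Omega(\log n/(\log\log n)^3)$.

The number of scans does stay polylogarithmic. With $k=1$, we can sort any family of sets of at most $s$ elements in $s$ scans, provided the sets occupy disjoint ranges of positions: the $i$th scan caches the $i$th element of each set in turn. The sampling scheme of [11] finds a pivot that discards a constant fraction of the candidates by $O(\log n)$ levels of merging and halving. Each level is such a family with $s=O(\log n)$. Hence $p_1(n)=O(\log^3n)$. Unlike (2), this bound uses the free memory for comparison outcomes.

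## 7 Conclusion

The logarithmic factor in deterministic multi-scan selection is inherent. For every fixed number of scans, filtering with Greenwald–Khanna summaries has optimal cache size up to a constant factor. For all caches between $\log^2n$ and $n^{o(1)}$, it has the optimal number of scans to first order. With a constant cache, randomization reduces the order of growth of the number of scans.

### 7.1 Future Work

Our bounds are not tight in every regime.

- For growing $p$, Theorem 5.1 leaves a factor $\min\{p,\log\log n\}$. Can an algorithm gain this factor by remembering earlier comparisons?
- For constant $k$, the exponent of $\log n$ lies between $3/2$ and $3$. What is its value?
- Do the lower bounds extend to several pointers that move independently over a read-only array, with cost measured in scanned elements as in [10]?

# Appendix

## A Index of Notation

| Symbol | Meaning |
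|---|---|
| $n$, $m$, $\mu$, $\nu$ | input size, $\lceil n/2\rceil$, $\operatorname{ld}n$, $\operatorname{ld}\operatorname{ld}n$ |
| $p$, $k$ | number of scans, cache size |
| $k_p(n)$, $p_k(n)$ | optimal cache size, optimal number of scans |
| $P<Q$, $P\parallel Q$ | series and parallel composition |
| $K$, $W$, $H_i$ | rounds, cells per stack, cells held after round $i$ |
| $\lambda$ | tolerated load |
| $D$, $\eta$, $R$ | recursion depth, drift rate, number of steps of a complete drift |
| $L,X,Y,U$ | parts of a fork |
| $b$, $t$ | numbers of rows and columns of a grid |

## B Proof of the Nesting Lemma

We define a recursive procedure. A call of *level* $j$ plays $2^j$ rounds and ends with a total order on its cells. It then chooses as $\mathit{Mid}$ a longest stretch of consecutive cells that are not held. This stretch may be empty.

A call of level $0$ has a single cell. A call of level $j\ge1$ first makes a call of level $j-1$, with result $\mathit{Lo}_1<\mathit{Mid}_1<\mathit{Hi}_1$. It then makes a second such call, whose cells it places between $\mathit{Lo}_1$ and $\mathit{Hi}_1$, parallel to $\mathit{Mid}_1$. This is legal because no cell of $\mathit{Mid}_1$ is held. Finally it fixes the order
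$$\mathit{Lo}_1<\mathit{Lo}_2<\mathit{Mid}_1<\mathit{Mid}_2<\mathit{Hi}_2<\mathit{Hi}_1 .$$

For a call $v$, let $g(v)$ be the size of its $\mathit{Mid}$. For a call of level $j\ge1$, let $r(v)$ be the number of cells of its first half that are still held when it ends. We make three observations.

- The stretch $\mathit{Mid}_1\cup\mathit{Mid}_2$ has no held cell. So $g(v)$ is at least the sum of $g$ over the two subcalls.
- The $2^{j-1}-r(v)$ unheld cells of the first half lie in at most $r(v)+3$ stretches, each of length at most $g(v)$. So $r(v)+3\ge2^{j-1}/(g(v)+1)$.
- Each cell $x$ counted by $r(v)$ belongs to $H_i$ for all $2^{j-1}$ rounds $i$ of the second half, and the pair $(x,i)$ determines $v$. So $v$ contributes $2^{j-1}r(v)$ to $\sum_i|H_i|$.

Suppose that the outermost call has $g<K/8$. By the first observation, the average of $g$ over the $K/2^j$ calls of level $j$ is below $2^j/8$. For $j\ge6$, the average of $g+1$ is then below $\frac9{64}2^j$. By the second observation and the convexity of $1/x$, the average of $r$ exceeds $\frac{32}9-3>\frac12$.

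By the third observation, each of the $4\lambda$ levels $6,\dots,4\lambda+5$ contributes more than $K/4$ to $\sum_i|H_i|$. So the load exceeds $\lambda$. ∎

## C Proof of the Drifting Lemma

### C.1 The strategy

Let $T_j=(2^RW)^j$. A call $\mathrm{Drift}(j,w)$ plays $T_j$ rounds, unless it is aborted. In each round it is in charge of the top $w$ cells of the stack. The adversary runs $\mathrm{Drift}(D,W)$.

A call with $j=0$ lasts one round. It marks its cells as waste and returns them as $\mathit{Lo}$, with empty $\mathit{Mid}$ and $\mathit{Hi}$.

A call with $j\ge1$ divides its rounds into *epochs*, and each epoch into *slots* of $T_{j-1}$ rounds. It keeps its cells in the form
$$\Big(\mathit{Old}\;\parallel\;\big(F<A<(M\parallel I)\big)\Big)\;<\;B. \tag{6}$$
All parts are initially empty. Their roles are as follows.

- $\mathit{Old}$ is the parallel composition of what remains of earlier epochs.
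- $F$ is the *flat part* of the current epoch. It is a series of $f$ *layers*, one for each of the $f$ lowest heights in the call's charge. Each layer is a chain of waste below an antichain of non-waste cells.
- $A$ and $B$ are chains of waste. Whatever joins them is linearized.
- $M$ is the parallel composition of the $\mathit{Mid}$ parts of the subcalls completed in this epoch.
- $I$ consists of the cells of the running subcall.

Each epoch starts with $f=w$. At the beginning of each slot with $f<w$, the call starts a subcall $\mathrm{Drift}(j-1,w-f)$. In each round, the lowest $f$ of its $w$ cells join the antichains of their layers, and the others go to the subcall.

Once $H_i$ is known and the subcall has finished its own work for round $i$, the call performs four steps.

1. Every cell that has just joined $F$ and is held becomes waste. It moves to the top of the chain in its layer.
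2. If the subcall has completed, its $\mathit{Lo}$ joins the top of $A$, its $\mathit{Mid}$ joins $M$, and its $\mathit{Hi}$ joins the bottom of $B$.
3. If this round completes slot number $2^a$ of the epoch, for an integer $a\ge0$, replace $f$ by $\lfloor(1-\eta)f\rfloor$. The layers of $F$ beyond the lowest $f$ become waste and join the bottom of $A$.
4. If no cell of $F\cup A$ is held, or if this is the call's last round, the epoch ends. A running subcall is aborted: all of $I$ becomes waste and joins the bottom of $B$. Then:
   - If rounds remain, $F<A<M$ joins $\mathit{Old}$ and a new epoch begins.
   - Otherwise, $F$ becomes waste and the call returns $\mathit{Lo}=F<A$, $\mathit{Mid}=\mathit{Old}\parallel M$ and $\mathit{Hi}=B$.

### C.2 Correctness

Comparing with (6), we see that every step only adds relations.

A cell that is not held never becomes held again. By induction on $j$, no held cell therefore lies in $M$, in $\mathit{Old}$, or (after Step 1) in an antichain of $F$. A new cell in $F$ is comparable to all cells of the call outside $\mathit{Old}$ and its own antichain. A new cell in $I$ is comparable to $F$, $A$ and $B$, and by induction to the held cells of $I$. The placement also respects the order within the stack.

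So the strategy is legal, and $\mathit{Mid}$ contains no held cell. Claim 1 of the lemma holds by construction.

For Claim 2, let $x<y$ be non-waste cells. They belong to the same epoch, and there are three cases.

- If both lie in its flat part, they lie in different layers, which are ordered by height.
- If both lie in its part $M$, they come from the same subcall, and we use induction.
- Otherwise $x\in F$ and $y\in M$. Since $f$ only decreases during an epoch, the heights remaining in $F$ are smaller than all heights passed to its subcalls.

### C.3 Counting the waste

We sum over all calls. Each round belongs to at most $D$ calls with $j\ge1$, and each cell joins at most one flat part.

*Step 1* marks at most $\sum_i|H_i|$ cells.

*Step 3* removes at most $\eta f+1$ layers of $2^aT_{j-1}$ cells each, where $f$ is the old value. Let $\rho$ be the number of rounds since the previous execution of Step 3 in this epoch, or since its start. Then $2^aT_{j-1}\le2\rho$, and $\rho f$ cells have joined $F$ in these rounds. We charge $2\eta$ to each of these cells and $2$ to each of these rounds. So all removed layers together contain at most $2\eta KW+2DK$ cells.

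*An abort* occurs at most once per epoch and marks at most $(w-f)T_{j-1}$ cells. In the same epoch, Step 3 has removed $w-f$ layers of at least $T_{j-1}$ cells each. So aborts mark at most $2\eta KW+2DK$ further cells.

*The final flat part* of a completed call is small. After $R$ executions of Step 3 in an epoch, we have $f\le We^{-\eta R}<1$. So $F$ is empty after slot $2^{R-1}$, and at all times $|F|\le2^RT_{j-1}W=T_j$. This is one cell per round of the call, and at most $DK$ cells in total.

*A call with $j=0$* marks at most $W$ cells. Suppose there is one in round $i$. Each of the $D$ enclosing calls has a subcall, so it is past the first slot of its epoch. That epoch did not end after round $i-1$, so its set $F\cup A$ contains a cell of $H_{i-1}$. These $D$ sets are disjoint, and hence $|H_{i-1}|\ge D$.

Adding the five contributions gives (3). ∎

## D Proof of the One-Scan Lemma

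**Parameters.** Under (N), we use Lemma 3.1 and put $\ell=8t'/K$.

Under (D), we use Lemma 3.2 with $\eta=\frac1{32}$, $D=8\lambda$ and $W=2^9\lambda$, and put $\ell=t'$. Here $K$ is a power of two with
$$\operatorname{ld}K=8\lambda(R+\operatorname{ld}W)\le192\,\lambda\operatorname{ld}W\le2^{11}\lambda\operatorname{ld}(2\lambda),$$
so $K$ divides $b'$. If the load is at most $\lambda$, then at most $K/8$ rounds have $|H_i|\ge D$. By (3), the fraction of waste cells is then at most $\frac18+\frac{41}{512}+\frac18<\frac12$.

In both cases $\ell$ is a multiple of $W$. Let $\beta=b/(4\ell)$. This equals $16b'K$ under (N) and $128b'$ under (D), so $\beta\ge12K$.

**Preparation.** Extend $X$ by Lemma 2.1, so that its columns are in series. Group its rows into $\beta$ *segments* of $4\ell$ consecutive rows.

A segment and a column share at most $4\ell$ elements, and at least $2\ell$ on average. So at least $\beta t/3$ such pairs share at least $\ell$ elements. For each of these pairs, choose $\ell$ of the shared elements and make them a chain, called a *run*. Cutting a run into $W$ consecutive parts of equal size makes it a stack of cells.

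In each column, group the runs from left to right into *batches* of $K$. Linearize the elements of the column that are in no complete batch, and put them below the rest of the column. The total number of complete batches is at least
$$\frac{\beta t}{3K}-t\;\ge\;\frac{\beta t}{4K}.$$

**Reading $X$.** The adversary plays one hiding game per batch. The set $H_i$ consists of the cells of the batch that have a cached element just after the segment of its $i$th run has been read. This obeys the rules of the game, because no element of $X$ was cached initially and each is read once. When a game ends, the adversary linearizes its $\mathit{Lo}$ and $\mathit{Hi}$. It moves them below and above, respectively, all $\mathit{Mid}$ parts and unread batches of the column.

This answers all comparisons. Elements of $Y$ have been neither read nor cached, so only two elements of the same column can pose a problem. If they lie in the same run, they are comparable. If they lie in different runs of one batch, the game makes them comparable. A cached element of an earlier batch lies in its $\mathit{Lo}$ or $\mathit{Hi}$.

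**Choosing a column.** At the end of each segment, at most $k$ cells are held in all columns together. So the sum of all $|H_i|$ over all games is at most $k\beta$.

Call a batch *light* if its load is at most $\lambda$. At most $k\beta/(\lambda K)\le\beta t/(8K)$ batches are not light. Hence some column has at least $\beta/(8K)$ light batches. Once $X$ has been read, the adversary builds $X'$ and $Y'$ from this column.

- Under (N), there are at least $2b'$ light batches. The $\mathit{Mid}$ of each is a chain of at least $\ell K/8=t'$ elements, of which we keep the largest $t'$. The first $b'$ of these chains form $X'$, and the next $b'$ form $Y'$. The rows of $X'$ are the chains, and column $j$ consists of their $j$th smallest elements.
- Under (D), there are at least $16b'/K$ light batches. The $\mathit{Mid}$ of each has at most $Kt'$ elements, and at least $Kt'/2$ of them lie in non-waste cells. The first $b'/K$ of these $\mathit{Mid}$ parts form $X'$, and the next $2b'/K$ form $Y'$. The rows of $X'$ are what remains of its $b'$ runs. Column $j$ consists of the elements in non-waste cells that have rank $j$ in their run. By Claim 2 of Lemma 3.2, these columns satisfy the hypothesis of Lemma 2.1.

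In both cases $X'$ is a $(b',t')$-grid and $|X'|\le|Y'|$. Moreover, the positions of $X'$ precede those of $Y'$, and no element of $Z=X'\parallel Y'$ is cached.

**Reading the rest.** Move all other elements of the column's $\mathit{Mid}$ parts below $Z$, so that $X=X^-<Z<X^+$. Apply Lemma 2.2 with $z=|X'|$. The result $L'<(X'\parallel Y')<U'$ satisfies (1). The remainder of the scan involves only the chains $L'$ and $U'$, so it ends in the required fork. ∎

## E Proof of the Lemma on Many Scans

Cut $Z$ by position into *runs* of $W$ elements, and make each run a chain. The *label* of an element is its rank in its run. Initially, all elements of $Z$ are *intact*.

**Invariant.** After $i\le q$ scans, the order has the form $L_i<(P_1\parallel P_2\parallel\cdots)<U_i$ with chains $L_i\supseteq L$ and $U_i\supseteq U$, and the following holds.

- The *block* $P_a$ is a subset of the $a$th group of $K^i$ consecutive runs, and has no cached element.
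- All intact elements lie in blocks, and at most $iN/(8q)$ elements of $Z$ are not intact.
- If $x<y$ are intact, then $x$ has a smaller label than $y$.

This is true for $i=0$.

**Scan $i+1$.** By Lemma 2.1, extend each block to $E_0<C_1<\dots<C_W<E_W$, where $C_h$ consists of its intact elements with label $h$. View the block as a stack whose cell of height $h$ is $E_{h-1}\cup C_h$, with $E_W$ added to the top cell. Cells may be empty.

On each batch of $K$ consecutive blocks, the adversary plays the strategy of Lemma 3.2. A round ends when the block's group of runs has been read, and the held cells are those with a cached element at that moment. This settles comparisons between different blocks of a batch.

Inside a block, we add one rule. When a run has been read, each of its cached elements that lies in an antichain $C_h$ moves directly below the rest of that antichain, and is no longer intact. Cached elements from earlier runs of a block are thus comparable to the whole block. Elements of the same run are comparable anyway.

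When a game ends, the elements of its waste cells are no longer intact. Its $\mathit{Lo}$ and $\mathit{Hi}$ are linearized and join the outer chains, which settles comparisons with later batches. Its $\mathit{Mid}$ becomes a new block.

The intact elements of one cell form an antichain, so Claim 2 of Lemma 3.2 preserves the condition on labels. It remains to count the losses. At most $k<D$ cells are held at any time, so by (3) the fraction of waste cells is at most $4\eta+(5D+k)/W$. There are $N/K^i$ cells with at most $K^i$ intact elements each. The additional rule affects at most $k$ elements per run. So the number of elements that cease to be intact is at most
$$N\Big(4\eta+\frac{7D}W\Big)\;\le\;\frac N{8q}.$$
This proves the invariant.

**Cleaning up.** After $q$ scans, the number $N/(WK^q)$ of blocks is a multiple of four. Let $X$ consist of the first quarter of the blocks, and $Y$ of the others. At most $N/8$ elements of $Z$ are not intact, so
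$$|L_q|+|X|\le|L|+\tfrac N8+\tfrac N4\le m\qquad\text{and}\qquad|L_q|+|Y|\ge|L|+\tfrac{3N}4-\tfrac N8\ge m .$$
Thus (1) holds.

The set $X$ has at least $N/8$ intact elements. Choose a set $Z'$ of $N/(8W)$ of them with a common label. It is an antichain of even size, and Lemma 2.1 extends $X$ to $X^-<Z'<X^+$. Lemma 2.2 with $z=|Z'|/2$ now yields a clean order of size $N/(8W)$. ∎
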